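\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Gam}{\mathbf{\Gamma}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Seidel representations and Frobenius structures]{Seidel representations\\ and Frobenius structures on quantum connections}
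\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By means of orbifold Seidel operators we prove the $p$-adic Gamma conjecture of Bai, Pomerleano and Seidel for every flag variety $G/P$ at every odd prime. At all but finitely many primes, we prove it for every Fano manifold carrying a torus action with isolated fixed points.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper uses the Seidel representation to construct overconvergent Frobenius structures on quantum connections. Here is the idea. Let a torus $T$ act on a Fano manifold. Each cocharacter $\nu$ of $T$ is a Hamiltonian loop and has a Seidel element \cite{Se}, and additive relations among cocharacters become multiplicative relations among Seidel elements. Tseng and Wang \cite{TW} used this principle for orbifolds, where a Seidel element may lie in a twisted sector, to find the quantum cohomology of toric orbifolds.

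In equivariant quantum cohomology, the relation $\nu+(-\nu)=0$ says that the quantum connections at the parameters $\lambda$ and $\lambda-\nu$ are isomorphic. The integers are dense in $\Z_p$, so this periodicity constrains the $p$-adic radius of convergence of the solutions. A \emph{rational} cocharacter is a loop for a quotient orbifold, and its Seidel operator involves a twisted sector. These operators determine the poles of the solutions as functions of $\lambda$, and they show that all poles cancel in the candidate Frobenius structure. A maximum principle then carries an easy estimate at $\lambda=\infty$ to $\lambda=0$.

Let us state the problem and the results. Let $X$ be a Fano manifold and let $A_X(q)$ be small quantum multiplication by $c_1(X)$, where a curve class $\beta$ has weight $q^{c_1(X)\cdot\beta}$. The quantum connection is $q\partial_q+A_X(q)$. Let $p$ be an odd prime and let $\pi^{p-1}=-p$. There is a unique power series $\Phi_X(t)$ of endomorphisms of $H^*(X)$ such that
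\begin{equation}\label{eq:frob}
\begin{gathered}
t\partial_t\Phi_X+A_X(\pi t)\,\Phi_X=p\,\Phi_X\,A_X(\pi t^p),\\
\Phi_X(0)\,\alpha=p^{-\deg(\alpha)/2}\,\Gamma_p(TX)\cup\alpha .
\end{gathered}
\end{equation}
Here $\Gamma_p(TX)$ is the characteristic class of Morita's Gamma function, see Section \ref{sec:gamma}. A power series is \emph{overconvergent} if its $p$-adic radius of convergence is greater than $1$.

\begin{conj}[Bai--Pomerleano--Seidel \cite{BPS}]\label{conj}
The series $\Phi_X(t)$ is overconvergent.
\end{conj}

\begin{thm}[See Theorem \ref{thm:main} and Corollaries \ref{cor:torus}, \ref{cor:GP}]\label{thm:intro}
Conjecture \ref{conj} holds in each of the following cases.
\begin{enumerate}
\item $X$ is a flag variety $G/P$ of any Lie type, and $p$ is any odd prime.
\item A torus acts on $X$ with finitely many fixed points, no tangent weight at a fixed point is divisible by $p$, and $X$ has no curve of anticanonical degree one.
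\item $\C^*$ acts on $X$ with finitely many fixed points, and no tangent weight at a fixed point is divisible by $p$.
\item $X$ is a smooth complete intersection of ample divisors $D_i$ in $G/P$, the class $-K_{G/P}-\sum D_i$ is ample, and either this class has degree at least two on all curves of $G/P$, or $p$ is at least the Coxeter number of every simple factor of $G$.
\end{enumerate}
\end{thm}

Case (3) applies, for all but finitely many $p$, to any Fano manifold with a torus action having isolated fixed points, for instance to any spherical Fano manifold. The conjecture is posed in \cite{BPS} for all monotone symplectic manifolds, and we do not prove it in that generality.

Conjecture \ref{conj} is proved in \cite{BPS} for toric Fano manifolds and for Grassmannians. For $\PP^1$ it goes back to Dwork's work on the Bessel equation \cite{Dw1}. The quantum connection of a minuscule $G/P$ is identified in \cite{LT} with a generalized Bessel connection, on which a Frobenius structure is constructed in \cite{XZ}. Complete intersections in projective space lead to hypergeometric equations, for which see \cite{Ke}. These results rest on exponential sums or explicit series. To our knowledge the case of a general $G/P$ was open, and our proof needs neither a mirror nor a formula for the solutions. For convergence of the big quantum cohomology of $G/P$ over $\C$, see \cite{LLYZ}.

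Several ideas below are due to others. The equivariant Seidel operators of integral cocharacters are the shift operators of \cite{OP,BMO,Ir2}, and Theorem \ref{thm:seidel} adapts Iritani's localization argument \cite{Ir2} to orbifold loops as in \cite{TW}. That a Frobenius structure should be analytic in the parameters and compatible with their integer shifts is Dwork's Boyarsky principle \cite{Dw2}. Etingof and Varchenko \cite{EV} derive arithmetic properties of connections from such shifts. Frobenius intertwiners in quantum $K$-theory, and the cancellation of their poles at roots of unity, are studied in \cite{Sm,KS}.

Section \ref{sec:prelim} collects the facts we need about quantum connections and $p$-adic norms. Section \ref{sec:seidel} computes the Seidel operators of rational cocharacters. The main theorem is proved in Section \ref{sec:main}, and it is applied to zero loci and to flag varieties in Sections \ref{sec:zero} and \ref{sec:hom}.

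In all that follows $p$ is odd, $K$ is a finite extension of $\Q_p$ containing $\pi$ and $\sqrt p$, and $|p|=1/p$. Except in \eqref{eq:frob}, degrees of cohomology classes are complex degrees.

\section{Preliminary on Quantum Connections}\label{sec:prelim}

\subsection{The $p$-adic Gamma Class}\label{sec:gamma}
Morita's function $\Gamma_p$ is the continuous function on $\Z_p$ with $\Gamma_p(0)=1$ such that $\Gamma_p(x+1)/\Gamma_p(x)$ equals $-x$ if $x$ is a unit and $-1$ otherwise. We use two classical facts, see \cite[Chapter 7]{Ro}.
\begin{enumerate}
\item The function $\Gamma_p(py)$ is a unit of the Tate algebra $\Q_p\langle y\rangle$ of power series converging on the closed unit disc.
\item Dwork's exponential $\exp(\pi(t-t^p))$ is overconvergent.
\end{enumerate}
The functional equation gives
\begin{equation}\label{eq:gamma}
\Gamma_p(py)=-(py-1)(py-2)\cdots(py-p+1)\,\Gamma_p(py-p).
\end{equation}
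Writing $a\in\Z_p$ as a nonnegative integer plus a multiple of $p$, we see from (2) that
\begin{equation}\label{eq:dwork}
\exp(\pi a(t-t^p))\ \text{ is overconvergent for every } a\in\Z_p.
\end{equation}
For a vector bundle with Chern roots $r_i$, the class $\Gamma_p$ is $\prod\Gamma_p(r_i)$, defined by Taylor expansion at $0$.

\subsection{Twisted Equivariant Quantum Cohomology}\label{sec:twisted}
We fix the following data.
\begin{enumerate}
\item A smooth complex projective variety $Y$, with an action of a torus $T_0$ having finitely many fixed points.
\item A globally generated $T_0$-equivariant vector bundle $E$ on $Y$, possibly zero, such that $c:=c_1(TY)-c_1(E)$ is ample.
\end{enumerate}
Let $T=T_0\times\C^*$, where the second factor acts trivially on $Y$ and scales $E$. Let $L$ be the cocharacter lattice of $T$, and write $\lambda=(\lambda_0,\mu)$ for the equivariant parameters. At a fixed point $x$, let $W_x$ and $W'_x$ be the multisets of weights of $T_xY$ and $E_x$, and put $W=\bigcup W_x$. Elements of $W$ do not involve $\mu$, while in elements of $W'_x$ the coefficient of $\mu$ is $1$.

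The ring $H=H_T^*(Y;\Q)$ is free over $\Q[\lambda]$. We use two bases of $H\otimes\Q(\lambda)=\bigoplus_x\Q(\lambda)$: a \emph{homogeneous basis} of $H$, and the \emph{fixed point basis} of idempotents. The twisted pairing is
\[
(\alpha,\beta)=\int_Y\alpha\beta\,e(E)=\sum_x\frac{\alpha|_x\,\beta|_x}{e_x},\qquad e_x=\frac{e(T_xY)}{e(E_x)}.
\]

For $d\ge1$, let $\Mbar_d$ be the space of genus zero stable maps $f:(C,x_1,x_2)\to Y$ of $c$-degree $d$. Let $E_d$ be the vector bundle on it with fibres $H^0(C,f^*E(-x_2))$. Pushing forward along the virtual class, define
\[
A_d\alpha=d\,\ev_{2*}\big(e(E_d)\ev_1^*\alpha\big),\qquad
M_d\alpha=\ev_{2*}\Big(\frac{e(E_d)\ev_1^*\alpha}{z-\psi_2}\Big).
\]
Then $A=c+\sum q^dA_d$ is twisted quantum multiplication by $c$, and $M(\lambda,z;q)=1+\sum q^dM_d$ is the fundamental solution. The operators $A_d$ and $M_d$ have degrees $1-d$ and $-d$. As $A_d$ preserves $H$, the series $A$ is a polynomial in $q$. We have the standard identities \cite{Gi,CG,Ir1}
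\begin{equation}\label{eq:qde}
zq\partial_qM=MA-cM,\qquad \big(M|_{z\to-z}\,\alpha,\,M\beta\big)=(\alpha,\beta).
\end{equation}
Let $D=\operatorname{diag}(D_x)$ be the diagonal part of $A_1$ in the fixed point basis.

\begin{lem}\label{lem:basic}\hfill
\begin{enumerate}
\item In a homogeneous basis, the entries of $M_d$ are rational functions whose denominators are products of $z$ and of forms $w+kz$, with $w\in W$ and $k\in\Z_{>0}$.
\item $\det M$ does not depend on $\lambda$.
\item $D_x$ is homogeneous of degree $0$, and $e(T_xY)D_x\in\Z[\lambda]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) On a $T$-fixed stable map the weight of $\psi_2$ is $0$ if $x_2$ lies on a contracted component, and has the form $-w/k$ otherwise. So a product of factors $\psi_2$ and $\psi_2+w/k$ vanishes in localized equivariant cohomology. After multiplication by the corresponding factors $z$ and $z+w/k$, the class $1/(z-\psi_2)$ becomes a polynomial, and $\ev_2$ is proper.

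(2) By \eqref{eq:qde}, $zq\partial_q\log\det M=\sum q^d\tr A_d$, and $\tr A_d$ is a polynomial in $\lambda$ of degree $1-d\le0$.

(3) Stable maps of degree one have no automorphisms, so the equivariant virtual class of $\Mbar_1$ is integral. Now use $e(T_xY)D_x=(A_1[x])|_x$.
\end{proof}

\subsection{Large Equivariant Parameters}
Put $N=e^{-qD/z}M$. The next lemma is a consequence of Givental's asymptotic form of $M$ \cite{Gi}. We include the proof. The degree of a rational function is the degree of its numerator minus that of its denominator.

\begin{lem}\label{lem:large}
In the fixed point basis and at $z=1$, the coefficients of $q^d$ in $N$ and in $N^{-1}$ have degree at most $-d/2$ in $\lambda$.
\end{lem}
\begin{proof}
Choose a class $\gamma$ with distinct values at the fixed points. Extend $A$ and $M$ to the point $s\gamma$ of twisted big quantum cohomology, with $s$ formal. Then \eqref{eq:qde} still holds, $z\partial_sM=M\circ(\gamma\,\star)$, and $M=e^{s\gamma/z}$ at $q=0$. We expand everything at $z=0$.

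The operator $\operatorname{ad}\gamma+z\partial_s$ is invertible on off-diagonal matrices over $\Q(\lambda)[[s,z]]$. Working order by order in $q$, we find matrices $F$ and $B$ over $\Q(\lambda)[[q,s,z]]$ with
\[
(\gamma\,\star)F+z\partial_sF=FB,
\]
where $B$ is diagonal, and $F-1$ is off-diagonal and divisible by $q$. The matrix $M'=MF$ satisfies
\[
z\partial_sM'=M'B,\qquad zq\partial_qM'=M'C-cM',
\]
where $C=F^{-1}(AF+zq\partial_qF)=c+\sum_{j\ge1}C_jq^j$. Cross differentiation gives $[B,C]+z\partial_sC=zq\partial_qB$. Since the differences of the diagonal entries of $B$ are units, $C$ is diagonal. In particular $C_1=D$ at $s=0$.

Now set $s=0$. The equation in $q$ has a unique solution with constant term $1$, so $M'=\exp(\sum_j C_jq^j/jz)$. Thus
\[
N=\exp\Big(\sum_{j\ge2}\frac{C_jq^j}{jz}\Big)F^{-1}.
\]
The coefficients of $q^d$ in $N^{\pm1}$ therefore have poles of order at most $d/2$ at $z=0$. They are homogeneous of degree $-d$ in $(\lambda,z)$, and the lemma follows.
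\end{proof}

\subsection{Gauss Norms}\label{sec:gauss}
In this subsection $\lambda_1,\dots,\lambda_r$ are arbitrary variables. Let $\cR$ be the ring obtained from $K[\lambda]$ by inverting all $w+k$, where $k\in\Z$ and $w$ is an integral linear form not divisible by $p$. For $a\in\Z^r$ and $\rho\in p^{\Z}$, the Gauss norm
\[
\Big|\sum f_i(\lambda-a)^i\Big|_{a,\rho}=\max|f_i|\rho^{|i|}
\]
is the supremum norm on the polydisc with centre $a$ and radius $\rho$. It is multiplicative, so it extends to quotients. Put $\|f\|_\rho=\max_a|f|_{a,\rho}$. Only finitely many distinct norms occur in this maximum. For $w$ and $k$ as above,
\begin{equation}\label{eq:linear}
|w+k|_{a,\rho}=\max(\rho,|w(a)+k|).
\end{equation}

The following three circles inequality holds even though elements of $\cR$ have poles.

\begin{lem}\label{lem:three}
Let $\rho_1=p^{-2}<\rho<\rho_2$ be powers of $p$. There are $\theta\in(0,1)$ and $C>0$ such that
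\[
\|f\|_\rho\le C\,\|f\|_{\rho_1}^{1-\theta}\,\|f\|_{\rho_2}^{\theta}\qquad\text{for all }f\in\cR.
\]
\end{lem}
\begin{proof}
Put $B(y)=\prod_{j=0}^{p^2-1}(y-j)$ and $b(s)=\prod_{j=0}^{p^2-1}\max(s,|j|)$. The function $b$ is strictly increasing. Define $\theta$ by $b(\rho)=b(\rho_1)^{1-\theta}b(\rho_2)^\theta$. Let $s$ be one of the three radii. By \eqref{eq:linear}, $|B(w+k)|_{a,s}=b(s)$ for every $a$. So multiplying $f$ by $B(w+k)$ multiplies both sides of the inequality by $b(\rho)$, and we may assume that $f$ is a polynomial. Write
\[
f=\sum_{i,n}f_{i,n}\,\lambda^i\,B(\lambda_1)^{n_1}\cdots B(\lambda_r)^{n_r},\qquad 0\le i_1,\dots,i_r<p^2.
\]
The affinoid defined by $|B(\lambda_j)|\le b(s)$ for all $j$ is the union of the polydiscs of radius $s$ with centres in $\Z^r$. Its algebra is free on the $\lambda^i$ over the Tate algebra of radius $b(s)$ in the variables $B(\lambda_j)$. On a reduced affinoid algebra the supremum norm is equivalent to the Banach norm \cite[6.2.4, Theorem 1]{BGR}. Hence $\|f\|_s$ is equivalent to $\max|f_{i,n}|\,b(s)^{|n|}$. These last norms satisfy the inequality with $C=1$.
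\end{proof}

\section{Seidel Operators}\label{sec:seidel}

\subsection{Orbifiber Bundles of Rational Cocharacters}
Let $\nu=(\nu_0,\nu_1)\in L\otimes\Q$, and let $m\geq1$ be minimal with $m\nu\in L$. Let $Y^\nu\subset Y$ be the fixed locus of the group $\boldsymbol{\mu}_m$ of $m$-th roots of unity, acting through $m\nu$. Define
\[
\cY_\nu=\big[\,Y\times(\C^2\setminus0)\,/\,\C^*\big],\qquad s\cdot(y,v_0,v_1)=(s^{-m\nu}y,\,s^mv_0,\,sv_1).
\]
This is a bundle over $\PP(m,1)$. Its fibre over $0=[0:1]$ is $Y$, and over $\infty=[1:0]$ it restricts to the orbifold $[Y/\boldsymbol{\mu}_m]$. The bundle $E$ induces a bundle $\cE$ on $\cY_\nu$. Each fixed point $x$ gives a section $\sigma_x$.

Let another copy of $\C^*$ act on the coordinate line of $v_0$ with weight $-z$. Then $T\times\C^*$ acts on the fibre over $0$ with parameter $\lambda$, and on the fibre over $\infty$ with parameter $\lambda-\nu z$. The tangent weights of the base are $-z$ at $0$ and $z/m$ at $\infty$.

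Let $\cO_\nu$ be the local ring of $\Q[\lambda,z]$ at the prime ideal of the subspace $\lambda_0=\nu_0z$. Thus $z$, and every linear form involving $\mu$, is a unit of $\cO_\nu$. Let
\[
\cH_\nu\subset\bigoplus_x\Q(\lambda,z)
\]
be the $\cO_\nu$-span of the vectors $(\alpha|_x(\lambda-\nu z))_x$ with $\alpha\in H_T^*(Y^\nu)$. It is a free module of full rank.

\begin{defn}
For a class $\sigma$ of degree one over the base, let $\Mbar_\sigma$ be the space of genus zero twisted stable maps $f:C\to\cY_\nu$ of class $\sigma$ with two markings \cite{AGV}. The first marking is untwisted, and the second has the monodromy that the sections $\sigma_x$ have at $\infty$. The \emph{Seidel operator} $S_\nu$ is defined on $\alpha\in H^*_T(Y^\nu)$ by
\[
(S_\nu\alpha,\beta)=\sum_\sigma q^{c(\sigma)}\int_{[\Mbar_\sigma]^{\rm vir}}\ev_1^*(\iota_{0*}\beta)\,\ev_2^*(\iota_{\infty*}\alpha)\,e\big(H^\bullet(C,f^*\cE)\big)
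\]
for all $\beta\in H$. Here $H^\bullet=H^0-H^1$, and $c(\sigma)$ is the degree on $\sigma$ of the vertical tangent bundle minus that of $\cE$. The map $\iota_0$ is the inclusion of the fibre over $0$. The map $\iota_\infty$ identifies $Y^\nu$ with the twisted sector over $\infty$ if $m>1$, and is the inclusion of the fibre if $m=1$.
\end{defn}

Since $\Mbar_\sigma$ is proper, the only denominators in these integrals come from the inverse Euler class of $H^1(C,f^*\cE)$. They are products of linear forms involving $\mu$. The twisted pairing is perfect on $H\otimes\cO_\nu$, so each coefficient of $S_\nu$ maps $\cH_\nu$ to $H\otimes\cO_\nu$.

\subsection{Seidel Operators at Isolated Fixed Points}
For $a\in\Q$ put
\[
\delta_a(y)=q^{-\lceil a\rceil}\,\frac{\prod_{j\le0}(y+jz)}{\prod_{j\le-a}(y+jz)},
\]
where $j$ runs over integers. For $a,b\in\Z$ we have
\begin{equation}\label{eq:cocycle}
\delta_{a+b}(y)=\delta_a(y)\,\delta_b(y-az).
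\end{equation}
Let $\Delta_\nu$ be the operator that is diagonal in the fixed point basis, with entries
\[
\Delta_{\nu,x}=\prod_{w\in W_x}\delta_{w(\nu)}(w)\Big/\prod_{w\in W'_x}\delta_{w(\nu)}(w).
\]

\begin{thm}\label{thm:seidel}
We have $S_\nu=M^{-1}\Delta_\nu R_\nu$, where $R_\nu$ is an automorphism of $\cH_\nu((q^{1/m}))$. If $\nu\in L$, then $R_\nu=M(\lambda-\nu z,z;q)$.
\end{thm}
\begin{proof}
For $\nu\in L$ and $E=0$ this is \cite[Theorem 3.14]{Ir2}, up to a power of $q$. We apply virtual localization \cite{GP,Liu} in the same way.
\begin{enumerate}
\item[Step 1:] \emph{Fixed maps.} A fixed map has exactly one component dominating the base. That component is a section invariant under $T$, hence is some $\sigma_x$. If the map contributes, the rest of its domain consists of a tree in $Y$ over $0$ carrying the first marking and a tree in $[Y/\boldsymbol{\mu}_m]$ over $\infty$ carrying the second. Either tree may be absent, and then the marking lies on $\sigma_x$.

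\item[Step 2:] \emph{The horizontal directions.} The tree over $0$, and the $\boldsymbol{\mu}_m$-cover of the tree over $\infty$, are connected of genus zero. So the pullback of the tangent bundle of the base has the same cohomology on $C$ as on $\PP(m,1)$. Its fixed part cancels the rotations of $\sigma_x$. Its moving part has weight $-z$, and also weight $z$ if $m=1$. This cancels the Euler classes produced by $\iota_{0*}$ and $\iota_{\infty*}$.

\item[Step 3:] \emph{The section.} A weight $w$ with $w(\nu)=a$ gives a line bundle of degree $-a$ on $\sigma_x$. Its $H^0$ has the weights $w+jz$ with $0\le j\le-a$, and its $H^1$ has those with $-a<j<0$. So $1/e(H^\bullet)=q^{\lceil a\rceil}\delta_a(w)/w$. Together with $q^{c(\sigma_x)}$, the vertical tangent bundle and $\cE$ therefore contribute
\[
q^{\epsilon(x)}\Delta_{\nu,x}/e_x .
\]
Here $\epsilon(x)$ is the sum of the numbers $\lceil w(\nu)\rceil-w(\nu)$ over $W_x$, minus their sum over $W_x'$. It depends only on the component of $Y^\nu$ containing $x$.

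\item[Step 4:] \emph{The trees.} The node over $0$ contributes $e_x$ from gluing and $1/(-z-\psi)$ from smoothing. So the sum over all trees at $0$, the absent one included, is $(M|_{z\to-z}\beta)|_x$.

Let $E^\nu$ be the $\boldsymbol{\mu}_m$-invariant part of $E|_{Y^\nu}$. The node over $\infty$ contributes $e(T_xY^\nu)/e(E^\nu_x)$ from gluing and $m/(z-\bar\psi)$ from smoothing, where $\bar\psi$ is the cotangent class of the coarse tree. So the sum over the trees at $\infty$ is the restriction to $x$ of
\[
R'\alpha=k_0\,\alpha+\frac{k_1}{e(E^\nu)}\sum_{d>0}q^d\,\ev_{2*}\Big(\frac{e(H^\bullet(C,f^*E))\ev_1^*\alpha}{z-\bar\psi_2}\Big).
\]
The sum is over two-pointed twisted stable maps to $[Y/\boldsymbol{\mu}_m]$, with equivariant parameter $\lambda-\nu z$. The constants $k_0,k_1$ are powers of $m$ that account for the gerbes at the marking and the node.
\end{enumerate}
Put $R_\nu=q^\epsilon R'$. We have shown that $(S_\nu\alpha,\beta)=(\Delta_\nu R_\nu\alpha,M|_{z\to-z}\beta)$, and \eqref{eq:qde} gives the formula for $S_\nu$. The weights of $\bar\psi_2$ are linear forms in $\lambda_0-\nu_0z$. As in Lemma \ref{lem:basic}(1), all denominators of $R'$ are therefore units of $\cO_\nu$. Its constant term is invertible, so $R_\nu$ is an automorphism. For $m=1$ it is $M(\lambda-\nu z,z;q)$.
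\end{proof}

The first consequence describes the poles of $M$ along $\lambda_0=\nu_0z$.

\begin{cor}\label{cor:lattice}
For every $\nu\in L\otimes\Q$, the operator $\Delta_\nu^{-1}M$ is an isomorphism from $(H\otimes\cO_\nu)((q))$ onto $\cH_\nu((q))$.
\end{cor}
\begin{proof}
By the theorem, $M^{-1}\Delta_\nu=S_\nu R_\nu^{-1}$ maps $\cH_\nu$ into $(H\otimes\cO_\nu)((q))$. Apply this to $-\nu$ and replace $z$ by $-z$. Writing $\overline M$ and $\overline\Delta$ for the resulting versions of $M$ and $\Delta_{-\nu}$, we find that $\overline M^{-1}\overline\Delta$ maps $\cH_\nu$ into the same module.

The product $\delta_a(y)\cdot\delta_{-a}(y)|_{z\to-z}$ equals $y/(y-az)$ if $a\in\Z$, and $y/q$ otherwise. Hence $(\Delta_\nu\alpha,\overline\Delta\beta)$ is the Poincar\'e pairing of $Y^\nu$ twisted by $e(E^\nu)$, at the parameter $\lambda-\nu z$, up to a power of $q$ on each component. This pairing is perfect on $\cH_\nu((q))$. For $h\in H$ and $\beta\in\cH_\nu$, \eqref{eq:qde} gives
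\[
(Mh,\overline\Delta\beta)=(h,\overline M^{-1}\overline\Delta\beta)\in\cO_\nu((q)).
\]
Thus $\Delta_\nu^{-1}Mh\in\cH_\nu((q))$.
\end{proof}

The second consequence is the periodicity of the connection.

\begin{cor}\label{cor:laurent}
For $\nu\in L$, the matrix $S_\nu=M(\lambda)^{-1}\Delta_\nu M(\lambda-\nu z)$ and its inverse are Laurent polynomials in $q$.
\end{cor}
\begin{proof}
By \eqref{eq:cocycle}, $S_{\nu+\nu'}(\lambda)=S_\nu(\lambda)S_{\nu'}(\lambda-\nu z)$. So it is enough to treat a set of generators of $L$. We take those $\nu$ on which all weights of $H^0(Y,E)$ are nonpositive. They generate $L$, because $\mu$ has coefficient $1$ in each such weight.

For these $\nu$ the bundle $\cE$ is globally generated, so the integrals defining $S_\nu$ are polynomials in $(\lambda,z)$. Their degree is a constant minus $c(\sigma)$, so they vanish for large $c(\sigma)$. Thus $S_\nu$ is a Laurent polynomial. By Lemma \ref{lem:basic}(2), $\det S_\nu=\det\Delta_\nu$ is a monomial in $q$, and so $S_\nu^{-1}$ is a Laurent polynomial too.
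\end{proof}

\section{Frobenius Structures on Quantum Connections}

\subsection{Main Result}\label{sec:main}
From now on $z=1$, and we write $M(\lambda;q)$, $N(\lambda;q)$, $\Delta_\nu(\lambda;q)$ and $\delta_a(y;q)$. By homogeneity, Corollary \ref{cor:lattice} remains true, with $\cO_\nu$ the local ring of $\Q[\lambda]$ along $\lambda_0=\nu_0$. We use the coordinates given by a basis of $L$, and write $K\langle\lambda\rangle$ for the Tate algebra of the unit polydisc. We assume that
\begin{equation}\label{eq:hyp}
\text{no $w\in W$ is divisible by $p$.}
\end{equation}
Let $\Gam(\lambda)$ be the diagonal operator with entries
\[
\prod_{w\in W_x}\Gamma_p(pw)\Big/\prod_{w\in W'_x}\Gamma_p(pw),
\]
and define
\begin{equation}\label{eq:Phi}
\Phi(\lambda;t)=M(p\lambda;\pi t)^{-1}\,\Gam(\lambda)\,M(\lambda;\pi t^p).
\end{equation}
We regard $\Phi$ as a map from the fibre of $H$ at $\lambda$ to the fibre at $p\lambda$. So its matrix in a homogeneous basis uses the values of that basis at $\lambda$ in the source and at $p\lambda$ in the target.

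\begin{prop}\label{prop:nopoles}
In a homogeneous basis, all coefficients of $\Phi$ and $\Phi^{-1}$ lie in $K\langle\lambda\rangle$. At $\lambda=0$, the constant term of $\Phi$ sends a class $\alpha$ of complex degree $k$ to $p^{-k}\,\Gamma_p(TY)\Gamma_p(E)^{-1}\alpha$.
\end{prop}
\begin{proof}
For $k\in\Z$ we have
\[
\Gamma_p(py)\,\delta_k(y;\pi t^p)=\delta_{pk}(py;\pi t)\,\Gamma_p(py-pk).
\]
For $k=1$ this is \eqref{eq:gamma} together with $\pi^{p-1}=-p$, and the general case follows from \eqref{eq:cocycle}. Now let $a\in\Z_{(p)}$. Put $k=\lceil a\rceil$, $f=k-a$ and $j=\lfloor pf\rfloor$, so that $pk=\lceil pa\rceil+j$ and $0\le j<p$. Using \eqref{eq:cocycle} again,
\begin{equation}\label{eq:match}
\Gamma_p(py)\,\delta_a(y;\pi t^p)=\delta_{pa}(py;\pi t)\,g_f(y-a),
\end{equation}
where
\[
g_f(\eta)=(\pi t)^{-j}\,\Gamma_p(p\eta-pf)\prod_{i=1}^j(p\eta-pf+i).
\]
The function $g_f$ is a power of $t$ times a unit of $K\langle\eta\rangle$, and it depends only on $a$ modulo $\Z$.

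Let $\nu=(\nu_0,0)\in L\otimes\Z_{(p)}$, and put $\widehat\cO=\operatorname{Frac}(K\langle\mu\rangle)[[\lambda_0-\nu_0]]$. On $Y^\nu$ the bundles $TY$ and $E$ split into eigenbundles of $\boldsymbol{\mu}_m$, labelled by the numbers $f$. Let $g$ be the product of the $g_f$ over the equivariant Chern roots of the eigenbundles of $TY$, divided by the same product for $E$. Multiplication by this characteristic class is an automorphism of $(\cH_\nu\otimes\widehat\cO)((t))$. By \eqref{eq:match},
\[
\Gam(\lambda)\,\Delta_\nu(\lambda;\pi t^p)=\Delta_{p\nu}(p\lambda;\pi t)\,g,
\]
and hence
\[
\Phi=\big(M^{-1}\Delta_{p\nu}\big)(p\lambda;\pi t)\circ g\circ\big(\Delta_\nu^{-1}M\big)(\lambda;\pi t^p).
\]
As $m$ is prime to $p$, we have $Y^{p\nu}=Y^\nu$. The values of a homogeneous class at $p\lambda-p\nu$ and at $\lambda-\nu$ differ by a power of $p$. So the substitution $\lambda\mapsto p\lambda$ turns $\cH_{p\nu}$ into $\cH_\nu$. Corollary \ref{cor:lattice} now shows that the coefficients of $\Phi^{\pm1}$ lie in $\widehat\cO$. The case $\nu=0$ also gives the stated constant term.

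By Lemma \ref{lem:basic}(1) and \eqref{eq:Phi}, each matrix entry of a coefficient of $\Phi^{\pm1}$ is an element of $K\langle\lambda\rangle$ divided by a product of forms $w+k$, with $w\in W$ and $k\in\Z$. Indeed, $pw+k$ is a unit unless $p\mid k$. By \eqref{eq:hyp}, $w+k$ is a prime element of $K\langle\lambda\rangle$, and it vanishes at some $\nu$ as above. If it occurs in the denominator, then it divides the numerator in $\widehat\cO$. The domain $K\langle\lambda\rangle/(w+k)$ embeds in $\widehat\cO/(w+k)$, so it divides the numerator in $K\langle\lambda\rangle$. In this way all denominators cancel.
\end{proof}

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp} and one of the following conditions:
\begin{enumerate}
\item[(a)] no curve in $Y$ has $c$-degree one;
\item[(b)] $\dim T_0=1$.
\end{enumerate}
Then $\Phi(0;t)$ and its inverse are overconvergent.
\end{thm}
\begin{proof}
In case (a) we have $D=0$. In case (b) we restrict $\lambda$ to a line $\mu=n\lambda_0$, with $n\in\Z$ chosen so that no weight of $E$ vanishes on it, and we use $\lambda_0$ as the coordinate. By Lemma \ref{lem:basic}(3) and \eqref{eq:hyp}, each $D_x$ is then a constant in $\Z_{(p)}$. The coefficients of $M^{\pm1}$ and $\Delta_\nu^{\pm1}$ are regular at the generic point of this line, so the preceding results restrict to it.

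In both cases $\lambda$ now ranges over a space with lattice $\Z^r\subset L$, the matrix $D$ is constant, and the coefficients of $N^{\pm1}$ lie in the ring $\cR$ of Section \ref{sec:gauss}. Moreover
\begin{equation}\label{eq:PhiN}
\Phi(\lambda;t)=N(p\lambda;\pi t)^{-1}\,\Gam(\lambda)\,e^{\pi D(t^p-t)}\,N(\lambda;\pi t^p).
\end{equation}

For a series of matrices $F=\sum F_dt^d$, put
\[
u_{a,\rho}(F)=\limsup_{d\to\infty}\frac1d\log|F_d|_{a,\rho}.
\]
This is minus the logarithm of a radius of convergence. It does not depend on the basis, and it satisfies $u(FF')\le\max(u(F),u(F'))$ and $u(F(t^p))=u(F)/p$. By \eqref{eq:dwork} there is $\varepsilon>0$ with $u(e^{\pm\pi D(t^p-t)})\le-\varepsilon$. Define
\begin{align*}
U(\rho)&=\max\big(-\varepsilon,\ u_{0,\rho}(N(\lambda;\pi t)),\ u_{0,\rho}(N(\lambda;\pi t)^{-1})\big),\\
V(\rho)&=\max\big(u_{0,\rho}(\Phi),\ u_{0,\rho}(\Phi^{-1})\big)\qquad(\rho\le1).
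\end{align*}
By Proposition \ref{prop:nopoles}, the values at $\lambda=0$ of the coefficients of $\Phi^{\pm1}$ are bounded by their norms $|\cdot|_{0,1}$. So it suffices to prove $V(1)<0$.

\begin{enumerate}
\item[Step 1:] \emph{$U(\rho)$ is finite for every $\rho$, and $U(\rho_2)<0$ for some $\rho_2>1$.}

In the fixed point basis, \eqref{eq:qde} reads
\[
(d+c|_x-c|_y)(M_d)_{xy}=\sum_{j\ge1}(M_{d-j}A_j)_{xy}.
\]
Only finitely many $A_j$ are nonzero, and $\big|d+c|_x-c|_y\big|_{0,\rho}\ge|d|$. So $|M_d|_{0,\rho}\le C^d/|d!|$ for some $C$, which is an exponential bound. Exponential bounds for $M^{-1}$ and $N^{\pm1}$ follow.

For $f\in\cR$ and $\rho\ge1$, \eqref{eq:linear} gives $|f|_{0,\rho}\le|f|_{0,1}\,\rho^{\deg f}$. By Lemma \ref{lem:large}, $U(\rho)\le\max(-\varepsilon,\,U(1)-\frac12\log\rho)$, which is negative for large $\rho$.

\item[Step 2:] \emph{For $\rho=1$ and for $\rho=p^{-1}$ there is $\theta\in(0,1)$ with}
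\begin{equation}\label{eq:convex}
U(\rho)\le(1-\theta)\,U(p^{-2})+\theta\,U(\rho_2).
\end{equation}

Since $D$ is constant and diagonal, $N(\lambda)S_\nu=\Delta_\nu N(\lambda-\nu)$ for all $\nu\in\Z^r$. By Corollary \ref{cor:laurent}, the matrices $S_\nu^{\pm1}$ and $\Delta_\nu^{\pm1}$ are Laurent polynomials in $q$. Hence $u_{a,\rho}(N(\lambda;\pi t)^{\pm1})$ is independent of $a\in\Z^r$, for every $\rho$. So $U(\rho)$ may be computed with $\|\cdot\|_\rho$ in place of $|\cdot|_{0,\rho}$. Now apply Lemma \ref{lem:three} to the entries of the coefficients of $N^{\pm1}$.

\item[Step 3:] \emph{With $\kappa=\max(0,U(1),U(p^{-1}))$, we have $U(p^{-2})\le\kappa$.}

Equation \eqref{eq:PhiN} gives
\begin{equation}\label{eq:V}
V(1)\le\max\big(U(p^{-1}),\,U(1)/p\big)\le\kappa .
\end{equation}
The coefficients of $\Phi^{\pm1}$ have no poles on the unit polydisc, so $V(p^{-1})\le V(1)$. Solving \eqref{eq:PhiN} for $N(p\lambda;\pi t)^{\pm1}$ and using the norm $|\cdot|_{0,1/p}$, we get
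\[
U(p^{-2})\le\max\big(V(p^{-1}),\,U(p^{-1})/p\big)\le\kappa .
\]
\end{enumerate}
Since $U(\rho_2)<0\le\kappa$, Step 3 and \eqref{eq:convex} give $U(1)<\kappa$ and $U(p^{-1})<\kappa$. By the definition of $\kappa$ this forces $\kappa=0$. So $U(1)$ and $U(p^{-1})$ are negative, and \eqref{eq:V} gives $V(1)<0$.
\end{proof}

\begin{cor}\label{cor:torus}
Conjecture \ref{conj} holds in cases \textup{(2)} and \textup{(3)} of Theorem \ref{thm:intro}. For a Fano manifold with a torus action having finitely many fixed points, it holds for all but finitely many $p$.
\end{cor}
\begin{proof}
For any Fano manifold $X$, with nonequivariant fundamental solution $M_X$, we have
\begin{equation}\label{eq:PhiX}
\Phi_X(t)=M_X(\pi t)^{-1}\,\Phi_X(0)\,M_X(\pi t^p).
\end{equation}
Indeed, the right side solves \eqref{eq:frob}, by \eqref{eq:qde} and the identity $c_1\circ\Phi_X(0)=p\,\Phi_X(0)\circ c_1$. Taking $Y=X$ and $E=0$, we get $\Phi_X(t)=\Phi(0;t)$, and Theorem \ref{thm:main} applies. For the last statement, restrict the action to a one-parameter subgroup with the same fixed points.
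\end{proof}

\subsection{Zero Loci}\label{sec:zero}
Let $i:X\hookrightarrow Y$ be the zero locus of a transverse section of $E$, with $n=\dim X\ge1$. It is Fano, since $c_1(X)=i^*c$. The section need not be invariant, and $X$ need not carry any torus action.

\begin{thm}\label{thm:zero}
Under the hypotheses of Theorem \ref{thm:main}, the series $\Phi_X$ preserves $i^*H^*(Y)$ and is overconvergent on it. Conjecture \ref{conj} holds for $X$ if, in addition, either $E$ is ample and \textup{(a)} holds, or $E$ is a sum of very ample line bundles.
\end{thm}
\begin{proof}
Functoriality of virtual classes \cite{KKP} gives $i^*\circ M|_{\lambda=0}=M_X\circ i^*$, and hence $i^*\circ A|_{\lambda=0}=A_X\circ i^*$; see \cite[Section 2]{Ir1}. Also $\Gamma_p(TX)=i^*(\Gamma_p(TY)/\Gamma_p(E))$. By \eqref{eq:PhiX}, $\Phi_X\circ i^*=i^*\circ\Phi(0;t)$, which proves the first claim.

Let $E$ be ample. By the Lefschetz theorem for ample bundles \cite[Theorem 7.1.1]{La} and hard Lefschetz, $i^*$ is onto in all real degrees other than $n$. Its image is a sub-Hodge structure stable under an ample class, so by the Hodge--Riemann relations the Poincar\'e pairing is nondegenerate on it. Let $H_{\rm van}\subset H^n(X)$ be the orthogonal complement.

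The self-adjoint operators $A_X$ and $\Gamma_p(TX)\,\cup$ preserve $i^*H^*(Y)$, hence $H_{\rm van}$. For degree reasons $\Gamma_p(TX)$ acts on $H_{\rm van}$ as $1$, and $A_X$ acts as $qA'$, where $A'$ counts curves of degree one. Therefore
\[
\Phi_X|_{H_{\rm van}}=p^{-n/2}\exp\big(\pi A'(t^p-t)\big).
\]
In case (a) we have $A'=0$. If $E$ is a sum of very ample line bundles, we may deform $X$ to a general hyperplane section of a smooth complete intersection in $Y$. Then $H_{\rm van}$ is its vanishing cohomology, on which the monodromy is absolutely irreducible \cite[Section 5]{De}. By deformation invariance $A'$ is a rational scalar. It is an integer, because the virtual class in degree one is integral. Now use \eqref{eq:dwork}.
\end{proof}

\subsection{The Homogeneous Case}\label{sec:hom}

\begin{cor}\label{cor:GP}
Conjecture \ref{conj} holds in cases \textup{(1)} and \textup{(4)} of Theorem \ref{thm:intro}.
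\end{cor}
\begin{proof}
Let $Y=G/P$ with $G$ semisimple of adjoint type, and let $T_0$ be a maximal torus. The tangent weights at the fixed points are roots. Every root belongs to a basis of the root lattice, so \eqref{eq:hyp} holds for all $p$. Effective curve classes are sums of classes of rational curves. As $TY$ is globally generated, these have anticanonical degree at least two. So (1) follows from Corollary \ref{cor:torus}.

For (4), take $E=\bigoplus\cO(D_i)$ with any linearization. Ample line bundles on $G/P$ are very ample. If no curve has $c$-degree one, Theorem \ref{thm:zero} applies with the maximal torus. Otherwise use the one-parameter subgroup on which every simple root has weight $1$. Its tangent weights are heights of roots. They are nonzero, and smaller in absolute value than the Coxeter number. So \eqref{eq:hyp} and (b) hold, and Theorem \ref{thm:zero} applies again.
\end{proof}

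\begin{example}
For $Y=\PP^1$ and $E=0$, at a fixed point $x$ with tangent weight $w$,
\[
(M1)|_x=\sum_{d\ge0}\frac{q^{2d}}{d!\,(w+1)(w+2)\cdots(w+d)}.
\]
Put $q=\pi t$. The radius of convergence is $1$ at $w=0$, but it is $p^{1/(2p-2)}$ for the Gauss norm $|\cdot|_{0,1}$. The poles of $M$ prevent this gain from reaching $w=0$. The series $\Phi$ has no poles, so it keeps the gain.
\end{example}

\begin{example}
Let $X$ be a smooth intersection of $\mathrm{Gr}(2,5)$ with a hyperplane and a quadric, that is, an ordinary Gushel--Mukai fourfold. Here $c$ is twice the hyperplane class $h$. For every odd $p$, the quantum connection of $X$ has an overconvergent Frobenius structure whose constant term is given by the class
\[
\Gamma_p(TX)=\frac{\Gamma_p(T\mathrm{Gr}(2,5))}{\Gamma_p(h)\,\Gamma_p(2h)}\Big|_X .
\]
\end{example}

\begin{thebibliography}{LLYZ}
\bibitem[AGV]{AGV} D. Abramovich, T. Graber, A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).
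\bibitem[BPS]{BPS} S. Bai, D. Pomerleano, P. Seidel, \emph{$P$-adic Gamma classes and overconvergent Frobenius structures for quantum connections}, arXiv preprint (2025).
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[BMO]{BMO} A. Braverman, D. Maulik, A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).
\bibitem[CG]{CG} T. Coates, A. Givental, \emph{Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES 43 (1974).
\bibitem[Dw1]{Dw1} B. Dwork, \emph{Bessel functions as $p$-adic functions of the argument}, Duke Math. J. 41 (1974).
\bibitem[Dw2]{Dw2} B. Dwork, \emph{On the Boyarsky principle}, Amer. J. Math. 105 (1983).
\bibitem[EV]{EV} P. Etingof, A. Varchenko, \emph{Periodic and quasi-motivic pencils of flat connections}, arXiv preprint (2024).
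\bibitem[Gi]{Gi} A. Givental, \emph{Elliptic Gromov--Witten invariants and the generalized mirror conjecture}, in Integrable systems and algebraic geometry, World Scientific, 1998.
\bibitem[GP]{GP} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[Ir1]{Ir1} H. Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier 61 (2011).
\bibitem[Ir2]{Ir2} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem[Ke]{Ke} K. Kedlaya, \emph{Frobenius structures on hypergeometric equations}, Contemp. Math. 779 (2022).
\bibitem[KKP]{KKP} B. Kim, A. Kresch, T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
\bibitem[KS]{KS} P. Koroteev, A. Smirnov, \emph{On the quantum $K$-theory of quiver varieties at roots of unity}, arXiv preprint (2024).
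\bibitem[LT]{LT} T. Lam, N. Templier, \emph{The mirror conjecture for minuscule flag varieties}, Duke Math. J. 173 (2024).
\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
\bibitem[LLYZ]{LLYZ} C. Li, Z. Liu, T. Y. Yu, C. Zhang, \emph{Convergence and semisimplicity of big quantum cohomology of flag varieties}, arXiv:2610.28418.
\bibitem[Liu]{Liu} C.-C. M. Liu, \emph{Localization in Gromov--Witten theory and orbifold Gromov--Witten theory}, in Handbook of moduli II, International Press, 2013.
\bibitem[OP]{OP} A. Okounkov, R. Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, Transform. Groups 15 (2010).
\bibitem[Ro]{Ro} A. Robert, \emph{A course in $p$-adic analysis}, Springer, 2000.
\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
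\bibitem[Sm]{Sm} A. Smirnov, \emph{Frobenius intertwiners for $q$-difference equations}, arXiv preprint (2024).
\bibitem[TW]{TW} H.-H. Tseng, D. Wang, \emph{Seidel representations and quantum cohomology of toric orbifolds}, arXiv preprint (2012).
\bibitem[XZ]{XZ} D. Xu, X. Zhu, \emph{Bessel $F$-isocrystals for reductive groups}, Invent. Math. 227 (2022).
\end{thebibliography}

\end{document}
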